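\documentclass[a4paper,10pt,leqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{questions}[theorem]{Questions}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),itemsep=1pt,topsep=4pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\dist}{\operatorname{dist}}
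\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Leb}{\operatorname{Leb}}

\title{\Large\textsc{The two-step Hopf bifurcation of the noisy Duffing--van der Pol oscillator}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arnold's two-step scenario for the stochastic Hopf bifurcation originates from simulations of the Duffing--van der Pol oscillator with parametric white noise. We describe the random attractor of this equation for all values of the bifurcation parameter and all noise intensities. Both steps are confirmed. The attractor is a point up to and including the first critical parameter. After the second one it contains an open disk, whose boundary attracts the punctured plane and carries a second family of invariant measures bifurcating from the origin.

The predicted invariant circle, however, exists for no parameter. From the first bifurcation on, the boundary of the attractor is an indecomposable continuum with positive entropy and a whole interval of rotation numbers. The proof needs no information about Lyapunov exponents away from the origin.
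\medskip

\noindent{\em 2020 Mathematics Subject Classification.} Primary 37H20, 37H30, 37B45, 60H10.

\noindent{\em Keywords: Stochastic Hopf Bifurcation, Random Attractors, Indecomposable Continua, Rotational Horseshoes.}
\end{abstract}

\section{Introduction}

Parametric noise replaces the complex eigenvalues at a Hopf point by two distinct Lyapunov exponents, which change sign one after the other. This observation led to a two-step scenario for the stochastic Hopf bifurcation \cite{ASS}, \cite[Chapter 9.4]{Arnold}. A first invariant measure should branch off the equilibrium when the upper exponent becomes positive. When the lower exponent follows, a second and unstable measure should appear, together with an invariant random circle, the {\em `torus'}, which attracts the punctured plane. The scenario was drawn from simulations of the noisy Duffing--van der Pol oscillator
\begin{equation}\label{e.dvdp}
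dx=y\,dt\ ,\qquad dy=(\alpha x+\beta y-x^3-x^2y)\,dt+\sigma x\,dW\ .
\end{equation}
Later computations by Keller and Ochs \cite{KO} pointed to a much more complicated set than a circle.

Several parts of this picture have been established. Baxendale \cite{Bax94,Bax04} treated the first step at the level of the stationary distribution. Schenk-Hopp\'e \cite{SH} used random attractors and unstable sets to study the bifurcation under real noise, and Imkeller and Schmalfuss \cite{IS} constructed attractors under white noise. Anagnostopoulou, J\"ager and Keller \cite{AJK} proved that the full scenario, with a circle in each fibre, occurs for a class of maps which preserve the family of lines through the origin. They name the structure of the split-off set beyond such models as an open problem. For \eqref{e.dvdp} itself, neither this structure nor the second branch of measures has been determined, as far as we know (see also the account in \cite{DELR}). The purpose of this article is to settle both points.
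\medskip

We fix $\alpha<0$ and $\sigma>0$ and regard $\beta\in\R$ as the bifurcation parameter. Let $(\Omega,\PP,(\theta_t)_{t\in\R})$ be the two-sided Wiener space with its shift, and let $\ph_{s,t}=\ph_{s,t}(\omega)$ be the solution map of \eqref{e.dvdp} from time $s$ to time $t\ge s$. The {\em global attractor} $\cA_\beta$ is the random compact set which satisfies $\ph_{s,t}\cA_\beta(\theta_s\omega)=\cA_\beta(\theta_t\omega)$ and
\[
\lim_{t\to\infty}\dist\big(\ph_{-t,0}(K),\cA_\beta(\omega)\big)=0\qquad\text{for all bounded }K\subseteq\R^2 ,
\]
where $\dist$ is the Hausdorff semi-distance. Denote the Lyapunov exponents at the origin by $\lambda_1>\lambda_2$. By Lemma~\ref{l.thresholds} below, there are parameters
\[
\beta_1=-\beta_2<0<\beta_2\le \sigma^2/(4|\alpha|)
\]
such that $\lambda_i$ has the sign of $\beta-\beta_i$. A {\em continuum} is a compact connected set. It is {\em indecomposable} if it has more than one point and is not the union of two proper subcontinua. Such a set is neither locally connected nor path connected.

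\begin{theorem}\label{t.structure}
For each $\beta\in\R$ the following hold almost surely.
\begin{enumerate}
\item If $\beta\le\beta_1$, then $\cA_\beta=\{0\}$.
\item If $\beta_1<\beta\le\beta_2$, then $\cA_\beta$ is an indecomposable continuum of zero area which does not separate the plane.
\item If $\beta>\beta_2$, then the unstable set $\cU_\beta=\{z\mid\lim_{n\to\infty}\ph_{-n,0}^{-1}(z)=0\}$ is an open topological disk with closure $\cA_\beta$. The split-off set
\[
\cT_\beta\ =\ \cA_\beta\setminus\cU_\beta\ =\ \partial\cU_\beta\ =\ \partial\cA_\beta
\]
is an indecomposable continuum of zero area, and $\lim_{n\to\infty}\dist(\ph_{-n,0}(K),\cT_\beta)=0$ for all compact $K\subseteq\R^2\setminus\{0\}$.
\end{enumerate}
In particular, there is no $\beta$ for which $\R^2\setminus\{0\}$ contains an invariant random Jordan curve.
\end{theorem}

Our second result concerns the dynamics on these sets. By an {\em invariant measure} we mean a probability measure on $\Omega\times\R^2$ with marginal $\PP$ which is preserved by the skew product $(\omega,z)\mapsto(\theta_t\omega,\ph_{0,t}z)$. The {\em rotation number} of a non-zero orbit is $\lim_{t\to\infty}\vartheta(t)/t$, where $\vartheta(t)$ is a continuous polar angle along it. Let $s_n(\omega,\eps)$ be the largest number of orbits starting in $\partial\cA_\beta(\omega)$, any two of which are $\eps$ apart at some time in $\{0,\ldots,n\}$.

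\begin{theorem}\label{t.dynamics}
Suppose $\beta>\beta_1$. Then there exist $\eps>0$ and a compact interval $I$ of positive length such that the following hold.
\begin{enumerate}
\item The topological entropy on $\partial\cA_\beta$ is positive. More precisely, almost surely
\[
\liminf_{n\to\infty}\frac1n\log s_n(\omega,\eps)\ \ge\ \frac{\log2}{\pi}\,|I|\ .
\]
\item For every $\rho\in I$ there is an ergodic invariant measure, carried by $\partial\cA_\beta\setminus\{0\}$, for which almost every orbit has rotation number $\rho$.
\end{enumerate}
\end{theorem}

Thus uncountably many ergodic measures appear at the first step already. Finally, both critical parameters are dynamical bifurcation points in the sense of \cite[Chapter 9]{Arnold}.

\begin{prop}\label{p.branches}
\begin{enumerate}
\item As $\beta\searrow\beta_1$, the diameter of $\cA_\beta$ tends to zero in probability. Hence all invariant measures converge weakly to $\PP\times\delta_0$.
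\item For $\beta>\beta_2$ there are ergodic invariant measures $\nu_\beta$, carried by $\cT_\beta$, which converge weakly to $\PP\times\delta_0$ as $\beta\searrow\beta_2$. For $\beta$ close to $\beta_2$ they are unstable: area grows exponentially along $\nu_\beta$-almost every orbit.
\end{enumerate}
\end{prop}

\begin{rem}
\begin{enumerate}
\item Arbitrary positive coefficients in front of $x^3$ and $x^2y$ reduce to \eqref{e.dvdp} by rescaling $x$ and $t$. The exceptional null sets above may depend on $\beta$.
\item In the random models of \cite{AJK}, the sets in Theorem~\ref{t.structure}(b) and (c) are a segment and a circle. The difference is due to shear, which those models exclude. For the measurable system \eqref{e.dvdp}, part (a) also answers the counterpart of the question in \cite{AJK} whether the attractor is still trivial at the first critical parameter.
\item Theorem~\ref{t.dynamics} comes from a random topological horseshoe. We use crossing continua as Kennedy and Yorke \cite{KY} do, and the horseshoe is rotational in the sense of Passeggi, Potrie and Sambarino \cite{PPS}. The creation of folds by a kick followed by sheared relaxation is the mechanism of Wang and Young \cite{WY}. Indecomposable continua were related to rotation intervals in \cite{BG}, and were observed in noisy systems in \cite{SKGY}.

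Existing constructions of random horseshoes start from positive entropy \cite{HL} or from a positive exponent along typical orbits \cite{Ten}. Neither is available here, since the exponent of the stationary distribution of \eqref{e.dvdp} can have either sign \cite{Bax04}.
\item It is not hard to see that some noise paths fold the attractor. The difficulty is that later noise may undo the folds. We therefore work backwards in time, and show that a finite list of noise patterns contains, for any given later noise, one pattern whose fold survives. Conditioning on a stationary trajectory then shows that a suitable pattern occurs with positive frequency.
\end{enumerate}
\end{rem}

\begin{questions}
\begin{enumerate}
\item Can $\nu_\beta$ be chosen as a random two-point measure, as in Arnold's scenario? Our construction does not show this.
\item How do the entropy and the set of all rotation numbers scale as $\beta\searrow\beta_1$ or $\sigma\to0$? Our lower bounds are not explicit.
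\end{enumerate}
\end{questions}

Section~\ref{s.prelim} collects estimates at infinity and at the origin. In Section~\ref{s.control} we construct the folding noise patterns. Section~\ref{s.regimes} treats the three parameter regimes, except for indecomposability. Theorems~\ref{t.dynamics} and \ref{t.structure} are proved in Sections~\ref{s.horseshoe} and \ref{s.indec}, and Proposition~\ref{p.branches} in Section~\ref{s.critical}.

\section{Notation and preliminaries}\label{s.prelim}

We write $B_r$ for the open disk of radius $r$ about the origin, and $C,c$ for positive constants which may change from line to line. We abbreviate $\cA_t=\cA_\beta(\theta_t\omega)$ and $\cA=\cA_0$, and likewise for other random sets. Let $\Omega_1=\{w\in C[0,1]\mid w(0)=0\}$, with Wiener measure again denoted by $\PP$, and let $\ph_w$ be the time-one map driven by $w$. Then $\ph_{n,n+1}=\ph_{w_n}$, where the increments $w_n\in\Omega_1$ of $\omega$ are independent.

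Let $\cG_t$ be generated by the noise in $[-t,0]$. If an event $F$ is determined by the noise before time $0$, then {\em L\'evy's zero-one law} says that $\PP(F\mid\cG_t)\to\mathbf 1_F$ almost surely as $t\to\infty$ through the rationals. In particular, $F$ occurs almost surely whenever these conditional probabilities do not tend to zero.

We also use the following consequence of the cut wire theorem \cite[Chapter V]{Nadler}. If a continuous real function on a continuum takes the values $a<b$, then its range on some subcontinuum is exactly $[a,b]$.

\subsection{Coordinates}

From now on we work with $z=(x,v)$, where $v=y-\beta x/2+x^3/4$. This change of variables is odd, preserves $x$ and area, and alters polar angles by less than $\pi$, so it affects none of our statements. Equation \eqref{e.dvdp} becomes $dz=X\,dt+\sigma x\partial_v\,dW$ with
\begin{equation}\label{e.drift}
X=v\partial_x+g(x)(x\partial_x+v\partial_v)+p(x)\partial_v\ ,
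\end{equation}
\[
g(x)=\frac\beta2-\frac{x^2}4\ ,\qquad p(x)=\hat\alpha x-\Big(1+\frac\beta4\Big)x^3+\frac{x^5}{16}\ ,\qquad \hat\alpha=\alpha+\frac{\beta^2}4\ .
\]
The It\^o and Stratonovich interpretations agree. For $\zeta=\sigma W$ and $u=v-\zeta x$ we obtain the ordinary differential equation
\begin{equation}\label{e.pathwise}
\dot x=u+(g+\zeta)x\ ,\qquad \dot u=(g-\zeta)u+p(x)-\zeta^2x\ .
\end{equation}
Hence solutions are defined for every continuous path and depend smoothly on the path, the initial value and $\beta$. Forward blow-up is excluded by Lemma~\ref{l.dissipative}. So $\ph_{s,t}$ is an odd diffeomorphism of $\R^2$ onto an open subset, and $\ph_{s,t}^{-1}$ is defined on this subset.

Let $\Phi_{s,t}=D\ph_{s,t}(0)$. Gronwall's inequality for \eqref{e.pathwise} yields $C_n=\exp(C+C\|w_n\|_\infty^2)$ such that
\begin{equation}\label{e.local}
\|\Phi_{n,n+1}^{\pm1}\|\le C_n\qquad\text{and}\qquad|\ph_{n,n+1}^{\pm1}(z)-\Phi_{n,n+1}^{\pm1}z|\le C_n|z|^2\quad\text{for }|z|\le1/C_n\ .
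\end{equation}
The $C_n$ are i.i.d.\ and have a finite moment of some positive order.

\subsection{The global attractor}

We need moment bounds and therefore give a direct construction. Put $b_0=\beta+3$ and
\[
q=y-b_0x+x^3/3\ ,\qquad V=q^2/2+x^4/4\ ,\qquad D_k=\{V\le k\}\ .
\]
The sets $D_k$ are compact and exhaust the plane.

\begin{lemma}\label{l.dissipative}
There are functions $L,L'\ge0$ on $\Omega_1$ with $\EE L^2<1$ and $\EE L'^2<\infty$, which can be chosen locally independent of $\beta$, such that for all $z$ and all $t\in[0,1]$
\[
V(\ph_{0,1}z)\le LV(z)+L'\qquad\text{and}\qquad V(\ph_{0,t}z)\le L'(1+V(z))\ .
\]
\end{lemma}

\begin{proof}
We have $\dot x=q+b_0x-x^3/3$ and $dq=(-3q+(\alpha-3b_0)x)\,dt+\sigma x\,dW$. For $\hat q=q-\zeta x$ and $\hat V=\hat q^2/2+x^4/4$ this gives
\[
\tfrac{d}{dt}\hat V\le-(3+\zeta)\hat q^2+(1+\zeta/3)\hat qx^3-x^6/3+(b_0+\zeta)x^4+C(1+\zeta^2)|\hat qx|\ .
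\]
The second term is at most $x^6/6+(3/2+\zeta+\zeta^2/6)\hat q^2$, and the last is at most $\hat q^2/2+C(1+\zeta^4)x^2$. By Young's inequality,
\[
\tfrac{d}{dt}\hat V\le(-2+\zeta^2/3)\hat V+C(1+\zeta^6)\ .
\]
Let $h\le1$ and $\zeta_*=\max_{[0,h]}|\zeta|$. Since $V\le e^h\hat V+C_h(1+\zeta^4)$, we get for $t\le h$
\begin{equation}\label{e.step}
V(\ph_{0,t}z)\le e^{h-2t+h\zeta_*^2/3}\,V(z)+C_h(1+\zeta_*^6)e^{h\zeta_*^2/3}\ .
\end{equation}
By Brownian scaling, the factor of $V(z)$ at $t=h$ has second moment $e^{-2h}(1+O(h^2))$. This is less than $1$ for small $h$ with $1/h\in\N$. Now compose $1/h$ independent steps.
\end{proof}

The series $V^*=\sum_{n\ge1}L(w_{-1})\cdots L(w_{-n+1})L'(w_{-n})$ converges in $L^2$. The compact set $\{V\le V^*+1\}$ absorbs every bounded set in the pullback sense. Non-integer starting times are covered by \eqref{e.step} with $h=1$, whose coefficients have integrable logarithms. By \cite{CF}, the global attractor exists and depends only on the noise before time $0$. It is symmetric under $z\mapsto-z$, and
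\begin{equation}\label{e.moments}
\cA\subseteq\{V\le V^*\}\ ,\qquad \EE\max_{0\le t\le1}\max_{\cA_t}V<\infty\ .
\end{equation}
A complete orbit which visits a bounded set at arbitrarily negative times lies in the attractor.

Choose $K$ with $\PP(\cA\subseteq B_K)>0$. Then $\cA_{-n}\subseteq B_K$ for infinitely many $n$. Along a subsequence of these times, each of the closed topological disks $\ph_{-n,0}(\overline{B_K})$ lies in the interior of the previous one, and their intersection is $\cA$. Thus {\em $\cA$ is a continuum with connected complement}.

Finally, we recall that the probability measures with marginal $\PP$ which are carried by a given random compact set form a weakly compact set. Consequently, every invariant random compact set carries an invariant measure \cite[Sections 1.5--1.6]{Arnold}. The same holds over any other measure-preserving base.

\subsection{Lyapunov exponents}

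The linearised equation induces a hypoelliptic and controllable diffusion on the projective line. It is classical that this diffusion has a unique stationary law, with smooth density and full support, and that its Poisson equation has smooth solutions (see \cite{AOP,Bax94} and \cite[Section 6.2]{Arnold}). The same is true in reversed time, where the top exponent is $-\lambda_2$.

The forward and backward generators are $\cL=X+\frac12\sigma^2x^2\partial_v^2$ and $\check\cL=-X+\frac12\sigma^2x^2\partial_v^2$. Denote those of the linearised equation by $\cL_0$ and $\check\cL_0$. By the above there are functions $\chi,\check\chi$, each of the form $\log|z|+\psi(z/|z|)$ with smooth $\psi$, such that $\cL_0\chi=\lambda_1$ and $\check\cL_0\check\chi=-\lambda_2$. The nonlinear part of $X$ has norm at most $C(x^2+x^4)|z|$. Hence
\begin{equation}\label{e.khas}
\cL\chi\ge\lambda_1-C(x^2+x^4)\qquad\text{and}\qquad\check\cL\check\chi\ge-\lambda_2-C(x^2+x^4)\ .
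\end{equation}

According to Imkeller and Lederer \cite{IL}, we have $\lambda_{1,2}=(\beta\pm m)/2$. Here $m=\langle s\rangle$, and $\langle\cdot\rangle$ is the mean for the probability density on $(0,\infty)$ which is proportional to
\[
s^{-1/2}\exp\big(2\sigma^{-2}(\hat\alpha s-s^3/12)\big)\ .
\]

\begin{lemma}\label{l.thresholds}
There is $\beta_2\in(0,\sigma^2/(4|\alpha|)]$ such that $\lambda_2$ has the sign of $\beta-\beta_2$ and $\lambda_1$ has the sign of $\beta+\beta_2$.
\end{lemma}

\begin{proof}
Let $\Var=\langle s^2\rangle-m^2$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\sigma^2+(4\alpha+\beta^2)m=\langle s^3\rangle\ge\langle s^2\rangle^2/m\ge m^3+2m\Var\ .
\]
If $\beta>0$ and $\lambda_2\le0$, then $m\ge\beta$ and therefore $\sigma^2\ge4|\alpha|\beta+2\beta\Var$. As $dm/d\beta=\beta\Var/\sigma^2$, it follows that $\beta\le\sigma^2/(4|\alpha|)$ and $d\lambda_2/d\beta\ge1/4$ at every such $\beta$. Since $\lambda_2<0$ for $\beta\le0$, this proves the first claim. The second follows from $\lambda_1(\beta)=-\lambda_2(-\beta)$.
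\end{proof}

\section{Control structure}\label{s.control}

\subsection{Attainable maps}

Let $\mathcal S$ be the semigroup generated by $\SL$ and the shears $(x,v)\mapsto(x,v+Kx^5)$ with $K\ge0$.

\begin{lemma}\label{l.control}
For each $\ell>0$ there is a polynomial $\varpi_\ell$ of degree four, with positive leading coefficient, such that the semiflow $N^\ell_\tau$ of
\begin{equation}\label{e.normalform}
\dot r=\beta r/2-\ell^2r^3/8\ ,\qquad\dot\vartheta=\varpi_\ell(r)
\end{equation}
has the following property. For all $\tau>0$ and $F_1,F_2\in\mathcal S$, the map $F_2\circ N^\ell_\tau\circ F_1$ is a locally uniform limit of maps $\ph_{0,\tau}(\omega)$.
\end{lemma}

\begin{proof}
We use the saturation method of geometric control theory \cite[Chapter 3]{Jur}. Call a vector field $Y$ {\em $\tau$-admissible} if its time-$t$ map, on any compact set where it is defined, is a uniform limit of maps $\ph_{0,t_n}(\omega_n)$ with $t_n\to\tau t$. By the Trotter product formula, the admissible pairs $(\tau,Y)$ form a convex cone. This cone is closed under locally $\mathcal C^1$ limits. It is also invariant under conjugation by the flow of any linear field $Y'$ for which $\pm Y'$ are $0$-admissible.

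Linear noise paths show that $X+sx\partial_v$ is $1$-admissible for all $s\in\R$. Dividing by $|s|\to\infty$, we find that $\pm x\partial_v$ are $0$-admissible. Conjugation by their flow turns $X$ into
\[
X+s(x\partial_x-v\partial_v)-s^2x\partial_v\ .
\]
Add $s^2x\partial_v$, divide by $|s|$ and let $s\to\pm\infty$. This shows that $\pm(x\partial_x-v\partial_v)$ are $0$-admissible. Conjugation by diagonal matrices now gives the $1$-admissible fields
\[
X_\ell=\ell^{-2}v\partial_x+g(\ell x)(x\partial_x+v\partial_v)+\ell p(\ell x)\partial_v\ .
\]
The limits $v\partial_x=\lim_{\ell\to0}\ell^2X_\ell$ and $x^5\partial_v=\lim_{\ell\to\infty}16\ell^{-6}X_\ell$ are $0$-admissible. So is $v\partial_x-x\partial_v$, and, as its flow is periodic, so is its negative. Thus every element of $\mathcal S$ is approximated in arbitrarily short time.

The average of $X_\ell$ over all rotations is $1$-admissible. It has the form \eqref{e.normalform}, and the leading term of $\varpi_\ell$ is $5\ell^6r^4/256$. To obtain the exact duration $\tau$, shorten the middle factor slightly and fill the remaining time with a constant path.
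\end{proof}

Since Wiener measure has full support, $\ph_{0,\tau}$ lies with positive probability in any neighbourhood of one of these maps.

Let $N=N^1_1$. In polar coordinates, $N(r,\vartheta)=(R(r),\vartheta+\Theta(r))$, where $R$ increases from $0$ to a finite limit $\varrho$. So $N$ maps the plane homeomorphically onto $B_\varrho$. Differentiating $\Theta(r)=\int_0^1\varpi_1(r_t)\,dt$, we get
\begin{equation}\label{e.twist}
\Theta'(r)=\frac{\varpi_1(R(r))-\varpi_1(r)}{\beta r/2-r^3/8}\ \longrightarrow\ +\infty\qquad(r\to\infty)\ .
\end{equation}
By scaling, $N^\ell_1(\R^2)=B_{\varrho/\ell}$. As the attractor is independent of the future noise, it follows that
\begin{equation}\label{e.small}
\PP(\ph_{0,1}(B_K)\subseteq B_\eps)>0\qquad\text{and}\qquad\PP(\cA\subseteq B_\eps)>0\qquad\text{for all }K,\eps>0\ .
\end{equation}
This way of shrinking an attractor is familiar from \cite{FGS}.

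\begin{lemma}\label{l.submersion}
Let $\cW\subseteq\Omega_1$ be open and $a_*\neq0$. Then $\{\ph_w(a_*)\mid w\in\cW\}$ is open. For each of its points there are a neighbourhood $O'$ of this point, a neighbourhood $O$ of $a_*$ and $c>0$ such that
\[
\PP(w\in\cW,\ \ph_w(a)\in\,\cdot\,)\ge c\Leb|_{O'}\qquad\text{for all }a\in O\ .
\]
\end{lemma}

\begin{proof}
Fix $w_*\in\cW$, and let $x(t)$ be the first coordinate of the orbit of $a_*$. The derivative of $w\mapsto\ph_w(a_*)$ in a smooth direction $h$ is $\sigma\int_0^1x(t)h'(t)\,D\ph_{t,1}e_2\,dt$. Suppose a covector annihilates all these vectors. Then the corresponding solution $(\xi_1,\xi_2)$ of the adjoint variational equation of \eqref{e.pathwise} satisfies $x\xi_2\equiv0$. The zeros of $x$ are simple, so $\xi_2\equiv0$. Since $\dot\xi_2=-\xi_1-(g-\zeta)\xi_2$, also $\xi_1\equiv0$. Hence the derivative is onto.

Choose smooth $h_1,h_2$, orthonormal in the Cameron--Martin space, on whose span it is invertible. Write $w=w'+s_1h_1+s_2h_2$, where the $s_i=\int h_i'\,dw$ are standard Gaussians independent of $w'$. Apply the inverse function theorem in $(s_1,s_2)$, with parameters $(w',a)$ near $(w_*',a_*)$, and integrate over $w'$. This gives both assertions.
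\end{proof}

\subsection{Folding}

We use $(r,\vartheta)\in(0,\infty)\times\R$ as coordinates on the universal cover of the punctured plane, and write $+\pi$ for the shift in $\vartheta$. For $S\subseteq\{x>0\}$, let $\tilde S$ be the lift with $|\vartheta|<\pi/2$. Let $\tilde\ph_{s,t}$ be the lift which is continuous in $t$ and equals the identity at $t=s$. It commutes with $+\pi$, because $\ph_{s,t}$ is odd.

Given $a_*=(x_*,v_*)$ with $x_*>0$ and $b\ge x_*$, we let
\begin{equation}\label{e.Q}
D=[-b,b]^2\ ,\qquad Q=[x_*/4,x_*/2]\times[-b,b]\ ,
\end{equation}
and cut $Q$ by vertical lines into equal thirds $Q_1,Q_2,Q_3$, numbered from left to right. A {\em crossing} of one of these rectangles, or of a lift of it, is a continuum in it which meets both vertical sides. A {\em wall} is an arc which meets both $\overline{B_{\varrho/2}}$ and $\R^2\setminus B_{2\varrho}$.

A wall may spiral arbitrarily, so that no single map can wrap $Q$ across all walls. The next lemma shows that finitely many patterns suffice.

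\begin{lemma}[Folding lemma]\label{l.fold}
There are finitely many non-empty open sets $\cW_j\subseteq\Omega_1$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\ph_w(D)\subseteq B_{2\varrho}$ for all $j$ and $w\in\cW_j$.
\item There are a neighbourhood $O\subseteq\{x>x_*/2\}$ of $a_*$, a non-empty open set $O'\subseteq B_{\varrho/2}$ and $c>0$ such that $\PP(w\in\cW_j,\ \ph_w(a)\in\,\cdot\,)\ge c\Leb|_{O'}$ for all $j$ and $a\in O$.
\item For every wall $\gamma$ there is an index $j$ such that the following holds for each $w\in\cW_j$. Some subarc of $\gamma$ has a lift $\tilde\gamma$ such that $\tilde\ph_w(\cC)$ meets both $\tilde\gamma$ and $\tilde\gamma+\pi$ for all crossings $\cC$ of $\tilde Q$. Moreover, if $\gamma'$ is a wall disjoint from $\gamma$ and $\cC$ is a crossing of some $Q_i$, then $\ph_w(\cC)$ meets both $\gamma$ and $\gamma'$.
\end{enumerate}
\end{lemma}

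\begin{proof}
{\em Step 1: Thin annuli.} Let $|z_1|=\varrho$ and $|z_2-z_1|=\varrho/2$. There is $M\in\SL$, arbitrarily close to the identity, such that $z_1$ and $z_2$ lie strictly on opposite sides of the ellipse $M(\partial B_\varrho)$. This is clear if $|z_2|\ne\varrho$. Otherwise take $M=\exp(t(z_1z_1^T-z_2z_2^T))$ with small $t>0$, and note that $z_2\ne\pm z_1$.

The pairs $(z_1,z_2)$ form a compact set. Hence there are finitely many $M_j\in\SL$ with $\|M_j\|<3/2$ and a number $\eta\in(0,\varrho/10)$ such that each pair is separated by one of the annuli
\[
E_j=M_j\{\varrho-\eta\le|z|\le\varrho+\eta\}\ \subseteq\ \{\varrho/2<|z|<2\varrho\}\ .
\]
Every wall $\gamma$ contains such a pair, joined by a subarc which stays within distance $\varrho/2$ of $z_1$. So for some $j$ it contains an arc $\gamma_0\subseteq E_j$ which joins the two boundary curves of $E_j$ and lies in an open half-plane bounded by a line through $0$. This is the index required in (iii).

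{\em Step 2: Model maps.} Fix $a'$ with $0<|a'|<\varrho/2$, and choose $M_j'\in\SL$ with $M_jNM_j'(a_*)=a'$. Let
\[
f_j=M_j\circ N\circ M_j'\circ h_K\ ,\qquad h_K(x,v)=(x,v-K\xi(x))\ ,\qquad\xi(x)=x(x_*^4-x^4)\ .
\]
Then $h_K\in\mathcal S$ for $K>0$, and $f_j(a_*)=a'$. We claim that for large $K$ the map $f=f_j$ satisfies the following open conditions.
\begin{enumerate}[label=(F\arabic*)]
\item $f(D)\subseteq B_{2\varrho}$, and $f(Q)$ lies in the interior of $E_j$.
\item For $i=1,2,3$, the minimum of a continuous polar angle of $M_j^{-1}f$ on the right side of $Q_i$ exceeds its maximum on the left side by more than $10\pi$.
\end{enumerate}
Indeed, $f_j(\R^2)=M_jB_\varrho\subseteq B_{2\varrho}$. The function $\xi$ is positive and strictly increasing on $[x_*/4,x_*/2]$. On $Q$, the vector $M_j'h_K(z)$ has length $K\xi(x)|M_j'e_2|+O(1)$, and its direction converges uniformly to a constant as $K\to\infty$. Thus (F1) follows from $R(r)\to\varrho$, and (F2) follows from \eqref{e.twist}. Fix such a $K$, and let $\cW_j$ be the set of all $w$ for which $\ph_w$ satisfies (F1) and (F2). This gives (i).

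{\em Step 3: Proof of (ii).} If $M\in\SL$ is close to the identity, then $Mf_j$ still satisfies (F1) and (F2), and $Mf_j(a_*)=Ma'$. By Lemma~\ref{l.control}, each of the sets $\{\ph_w(a_*)\mid w\in\cW_j\}$ is therefore dense in a neighbourhood of $a'$. By Lemma~\ref{l.submersion} these sets are open. So they have a common point in $B_{\varrho/2}$, and Lemma~\ref{l.submersion} at this point yields (ii).

{\em Step 4: Proof of (iii).} Measure angles after applying $M_j^{-1}$. The annulus $E_j$ lifts to a strip. Each lift of $\gamma_0$ separates the two ends of this strip and has angular width less than $\pi$. Thus a continuum in the strip meets such a lift if its range of angles contains that of the lift.

By (F1) and (F2), the lifted images of all crossings of $\tilde Q_i$ lie in the strip, and their ranges of angles contain a common interval of length $10\pi$. This interval contains the ranges of $\tilde\gamma$ and $\tilde\gamma+\pi$ for a suitable lift $\tilde\gamma$ of $\gamma_0$. Every crossing of $\tilde Q$ contains a crossing of $\tilde Q_i$, so the first assertion follows.

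A wall $\gamma'$ disjoint from $\gamma$ also contains an arc which traverses $E_j$. Each lift of this arc lies between two consecutive lifts of $\gamma_0$, and so has width less than $3\pi$. The interval therefore contains the range of one of these lifts as well.
\end{proof}

\section{The three parameter regimes}\label{s.regimes}

\noindent{\bf The case $\beta\le\beta_1$.} At $\beta=\beta_1$ there is no stable manifold to rely on. We show instead that small disks remain small for a time of infinite expectation.

\begin{lemma}\label{l.excursion}
Suppose $\lambda_1\le0$. There is an integer $\kappa\ge2$ such that for all large $s\in\N$ and $T=(\kappa s)^2$, with probability at least $2/\kappa^2$,
\[
\ph_{0,n}(B_{e^{-s}})\subseteq B_{e^{-s/3}}\quad\text{for }n=0,\ldots,T\qquad\text{and}\qquad\ph_{0,T}(B_{e^{-s}})\subseteq B_{e^{-\kappa s}}\ .
\]
\end{lemma}

\begin{proof}
Let $\xi_0$ be a unit vector, independent of the noise, whose direction has the stationary law. Put $\xi_t=\Phi_{0,t}\xi_0$. By It\^o's formula for $\chi$, we have $\log|\xi_t|\le S_t+C$ with the martingale $S_t=\sigma\int_0^t(x\partial_v\chi)(\xi_u)\,dW_u$. The integrand depends only on the direction. It does not vanish identically, since $\chi(1,v)\to\infty$ as $v\to\infty$. Hence $\langle S\rangle_t/t\to\varsigma^2>0$.

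By the invariance principle and the reflection principle, the probability of the event
\begin{equation}\label{e.walk}
\max_{t\le T}S_t<s/2\ ,\qquad S_T<-\kappa s
\end{equation}
converges, as $s\to\infty$, to the probability that a centred Gaussian of variance $\varsigma^2$ lies in $[1,1+1/\kappa]$. This is of order $1/\kappa$. Fix $\kappa$ such that it exceeds $2/\kappa^2$.

The direction of $\xi_k$ has bounded density and is independent of $\Phi_{k,n}$. Comparing it with the most expanded direction of $\Phi_{k,n}$, we get $\PP(\|\Phi_{k,n}\||\xi_k|>T^3|\xi_n|)\le CT^{-3}$. Thus, for a suitable constant $c_1$ and with probability tending to one,
\begin{equation}\label{e.poly}
\|\Phi_{k,n}\|\le T^3|\xi_n|/|\xi_k|\qquad\text{and}\qquad C_k\le T^{c_1}\qquad\text{for all }0\le k\le n\le T\ .
\end{equation}

Assume \eqref{e.walk} and \eqref{e.poly}, and let $z_n=\ph_{0,n}z$ with $|z|<e^{-s}$. We claim that $|z_n|\le2T^3e^{-s}|\xi_n|$ for $n\le T$. If this holds for all $k<n$, then $|z_k|\le CT^3e^{-s/2}\le1/C_k$ for large $s$. By \eqref{e.local} and variation of constants,
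\[
\frac{|z_n|}{|\xi_n|}\ \le\ T^3e^{-s}+\sum_{k<n}\frac{T^3C_k|z_k|^2}{|\xi_{k+1}|}\ \le\ T^3e^{-s}+CT^{10+2c_1}e^{-3s/2}\ \le\ 2T^3e^{-s}\ .
\]
This proves the claim. Together with \eqref{e.walk}, it gives both inclusions for large $s$.
\end{proof}

\begin{prop}\label{p.trivial}
If $\beta\le\beta_1$, then $\cA=\{0\}$ almost surely.
\end{prop}

\begin{proof}
For large $s$, let $\tau_s$ be the first $n\in\N$ with $\ph_{0,n}(B_{e^{-s}})\not\subseteq B_{e^{-s/3}}$. Apply Lemma~\ref{l.excursion} with $s,\kappa s,\ldots,\kappa^{k-1}s$ on consecutive time intervals. This gives $\PP(\tau_s>\kappa^{2k}s^2)\ge2^k\kappa^{-2k}$ for all $k$, and so $\EE\tau_s=\infty$.

Suppose that $F=\{\cA\not\subseteq B_\delta\}$ has positive probability for some $\delta>0$. Choose $K$ with $\PP(F,\ \cA\subseteq B_K)>0$ and a large $s$ with $e^{-s/3}<\delta$. By \eqref{e.small} and independence, the event
\[
F\cap\{\cA\subseteq B_K\}\cap\{\ph_{0,1}(B_K)\subseteq B_{e^{-s}}\}
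\]
has positive probability. On it, the return time to $F$ under $\theta_1$ is at least $\tau_s\circ\theta_1$, which is independent of this event. So the mean return time is infinite, contradicting Kac's lemma.
\end{proof}

\noindent{\bf The case $\beta\le\beta_2$.} Here we study single orbits in backward time.

\begin{prop}\label{p.thin}
If $\beta\le\beta_2$, then $\PP(z\in\cA)=0$ for every $z\ne0$. Hence $\cA$ has zero area and equals $\partial\cA$ almost surely.
\end{prop}

\begin{proof}
The process $\check z_t=\ph_{-t,0}^{-1}(z)$ is a diffusion with generator $\check\cL$. It exists for all time on $\{z\in\cA\}$. Whenever $|\check z_t|\ge\eps$, we have $\PP(z\notin\cA\mid\cG_t)\ge\PP(\cA\subseteq B_\eps)>0$. By L\'evy's law and continuity, $\check z_t\to0$ almost surely on $\{z\in\cA\}$. We show that this convergence has probability zero.

For $G=(v-\beta x/2)^2-\alpha x^2$, a computation and Lemma~\ref{l.thresholds} give
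\[
\check\cL_0G=(\sigma^2+2\alpha\beta)x^2\ge\sigma^2x^2/2\ .
\]
The nonlinear terms contribute $O(x^2|z|^2)$ near $0$. By \eqref{e.khas} and $\lambda_2\le0$, it follows that $\check\cL(\check\chi+KG)\ge0$ on a punctured neighbourhood of $0$ if $K$ is large. If $\check z_t\to0$, then from some integer time on, $(\check\chi+KG)(\check z_t)$ is the sum of a continuous local martingale and a non-decreasing process, and it tends to $-\infty$. But a continuous local martingale almost surely does not tend to $-\infty$. The last assertion follows from Fubini's theorem.
\end{proof}

\noindent{\bf The case $\beta>\beta_2$.} Now the origin is a repeller.

\begin{prop}\label{p.disk}
If $\beta>\beta_2$, then almost surely $\cU$ is an open topological disk containing $0$. The set $\cT=\cA\setminus\cU$ is a continuum of zero area which attracts all compact subsets of $\R^2\setminus\{0\}$, and $\cT=\partial\cU=\partial\cA$.
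\end{prop}

\begin{proof}
As $\lambda_2>0$, there is $k\in\N$ with $\EE\log\|\Phi_{0,k}^{-1}\|<-1$. By \eqref{e.local}, we have $|\ph_{0,k}^{-1}(z)|\le2\|\Phi_{0,k}^{-1}\||z|$ on a disk whose radius has integrable logarithm. Along the past of $\omega$, the products of these factors decay exponentially, whereas the radii and the $1/C_n$ decay at most subexponentially. Hence $\ph_{-n,0}^{-1}\to0$ uniformly on a disk of random positive radius.

Choose $\eps_0$ such that this radius exceeds $\eps_0$ with positive probability. Then it does so at infinitely many times $-n$. Along a subsequence of these, the closure of each disk $\ph_{-n,0}(B_{\eps_0})$ is contained in the next one, and the union of these disks is $\cU$. So $\cU$ is a simply connected domain in $\cA$, and $\ph_{-n,0}^{-1}\to0$ uniformly on its compact subsets.

Consequently, for compact $K\not\ni0$, the sets $\ph_{-n,0}(K)$ eventually avoid any compact subset of $\cU$. Since they approach $\cA$, they approach $\cT$. As $\cA$ is a nested intersection of closed disks, $\cT$ is a nested intersection of closed annuli, and thus a continuum.

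Next, we claim that $\PP(\overline{B_k}\subseteq\cU)>0$ for all $k$. Since $\beta>0$, we can choose $\ell$ small and then $\tau\in\N$ large such that $N_\tau^\ell(\partial B_{\eps_0})$ lies outside $\overline{B_k}$. By Lemma~\ref{l.control}, $\ph_{-\tau,0}(B_{\eps_0})\supseteq\overline{B_k}$ with positive probability. This event is independent of $\{B_{\eps_0}\subseteq\cU_{-\tau}\}$, and the claim follows.

Finally, fix a compact set $K$, and choose $k$ such that $\cT\subseteq\{1/k\le|z|\le k\}$ with positive probability. If $K$ meets $\cT$, then $\ph_{-n,0}^{-1}(K)$ meets this annulus for infinitely many $n$. For every $n$ for which it does,
\[
\PP(K\not\subseteq\cA\mid\cG_n)\ge\PP(\cA\subseteq B_{1/k})>0\ ,\qquad\PP(K\cap\cU\ne\emptyset\mid\cG_n)\ge\PP(\overline{B_k}\subseteq\cU)>0\ .
\]
By L\'evy's law, almost surely, if $K$ meets $\cT$ then it meets both $\cU$ and $\R^2\setminus\cA$. Taking for $K$ a single point shows that $\cT$ has zero area. Taking all closed disks with rational centre and radius shows that $\cT\subseteq\partial\cU\cap\partial\cA$. Clearly $\partial\cU$ and $\partial\cA$ are contained in $\cT$.
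\end{proof}

\section{A rotational horseshoe: Proof of Theorem~\ref{t.dynamics}}\label{s.horseshoe}

Throughout this section and the next, we assume $\beta>\beta_1$.

\subsection{A marked trajectory}

Let $z_t=\ph_{0,t}z$ with $z\ne0$. By Lemma~\ref{l.dissipative}, $\EE V(z_t)^2$ is bounded, and hence $\EE\chi(z_t)$ is bounded above. It\^o's formula and \eqref{e.khas} give
\[
\liminf_{t\to\infty}\frac1t\int_0^t\EE(x_s^2+x_s^4)\,ds\ge\lambda_1/C>0\ .
\]
By uniform integrability, any limit $\mu$ of the time-averaged laws of $z_t$ is a stationary distribution with $\mu\{x\ne0\}>0$ (compare \cite{Bax94}). By symmetry we may assume $\mu\{x>0\}>0$.

Fix an integer $k_0$ with $B_{2\varrho}\subseteq D_{k_0}$. Consider the Feller chain $Z_n=(a_n,\kappa_n)$ on $\R^2\times\N$ given by
\[
a_{n+1}=\ph_{w_n}(a_n)\ ,\qquad\kappa_{n+1}=\min\{k\ge k_0\mid\ph_{w_n}(D_{\kappa_n})\subseteq D_k\}\ .
\]
We have $\kappa_{n+1}\le L(w_n)\kappa_n+L'(w_n)+k_0+1$, so the expectations $\EE\kappa_n$ stay bounded. Hence the chain has a stationary law $\bar\mu$ with first marginal $\mu$. On an extension of $\Omega$, let $(Z_n,w_n)_{n\in\Z}$ be the corresponding stationary process. By the Markov property,
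\begin{equation}\label{e.condind}
\begin{array}{c}
\text{given the whole sequence $Z=(Z_n)_{n\in\Z}$, the $w_n$ are independent,}\\
\text{and the law of $w_n$ depends only on $(Z_n,Z_{n+1})$.}
\end{array}
\end{equation}

Choose $(a_*,k_*)$ in the support of $\bar\mu$ such that $a_*=(x_*,v_*)$ has $x_*>0$. By Poincar\'e recurrence, $a_0\in\cA$ almost surely. So we can choose $b$ in \eqref{e.Q} so large that $D_{k_*}\subseteq D$ and the event
\begin{equation}\label{e.large}
F_*=\{\cA\subseteq D\ \text{ and }\ \max\nolimits_{\cA}x>x_*/2\}
\end{equation}
has positive probability. Let $\cW_j$, $O$ and $O'$ be given by Lemma~\ref{l.fold}.

By parts (i) and (ii) of that lemma, each of the measures $\PP((Z_0,Z_1)\in\,\cdot\,,\ w_0\in\cW_j)$ dominates the same non-zero measure
\[
c\,\bar\mu|_{O\times\{k_*\}}\times\Leb|_{O'}\times\delta_{k_0}\ .
\]
Take densities with respect to the law of $(Z_0,Z_1)$. We obtain $p_0>0$ and a set $\Sigma\subseteq(O\times\{k_*\})\times(O'\times\{k_0\})$ with $p_1=\PP((Z_0,Z_1)\in\Sigma)>0$, such that
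\begin{equation}\label{e.switch}
\PP(w_0\in\cW_j\mid Z_0,Z_1)\ge p_0\qquad\text{for all $j$ whenever }(Z_0,Z_1)\in\Sigma\ .
\end{equation}
We call $n$ a {\em switching time} if $(Z_n,Z_{n+1})\in\Sigma$.

\subsection{Chains of positive density}

Let $H=\{x\ge x_*/2\}$. For integers $s<t$ we write $s\to t$ if $\ph_{s,t}(Q)\subseteq D$ and there is $k\in\Z$ such that
\begin{equation}\label{e.link}
\tilde\ph_{s,t}(\cC)\text{ meets both }\tilde H+k\pi\text{ and }\tilde H+(k+1)\pi\text{ for every crossing $\cC$ of $\tilde Q$}\ .
\end{equation}
Locally in $\omega$ only finitely many $k$ are possible, so $s\to t$ is a closed condition on $\omega$.

The continuum $\tilde\ph_{s,t}(\cC)$ in \eqref{e.link} reaches $|x|\ge x_*/2$ in each of two adjacent lifted half-planes, and it is contained in neither of them. Its projection lies in $D$. Hence it contains a crossing of $\tilde Q+k\pi$ and a crossing of $\tilde Q+(k+1)\pi$.

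\begin{lemma}\label{l.link}
Let $s<t$ be switching times. There is an index $j$, depending only on $Z$ and $w_{s+1},\ldots,w_{t-1}$, such that $w_s\in\cW_j$ implies $s\to t$.
\end{lemma}

\begin{proof}
Put $f=\ph_{s+1,t}$. We have $a_{s+1}\in B_{\varrho/2}$ and $f(a_{s+1})=a_t\in H$. Follow the horizontal ray from $a_t$ to the right until it first meets the boundary of the compact set $f(\overline{B_{2\varrho}})$. The preimage of this segment is a wall $\gamma$ with $f(\gamma)\subseteq H$.

Choose $j$ for this wall by Lemma~\ref{l.fold}(iii), and let $w_s\in\cW_j$. The connected set $\tilde f(\tilde\gamma)$ lies in $\tilde H+k\pi$ for some $k$. Then $\tilde f(\tilde\gamma+\pi)\subseteq\tilde H+(k+1)\pi$, and \eqref{e.link} follows. Further, $\kappa_{s+1}=k_0$ and $\kappa_t=k_*$, so that $\ph_{s,t}(Q)\subseteq f(D_{k_0})\subseteq D_{k_*}\subseteq D$.
\end{proof}

Let $\Xi$ be the set of pairs $(\omega,J)$, with $J\subseteq\Z$, such that $s\to t$ for any two consecutive elements $s<t$ of $J$. It is a closed subset of $\Omega\times\{0,1\}^\Z$ and is invariant under the joint shift.

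\begin{prop}\label{p.chain}
There is an ergodic shift-invariant probability measure $\hat\PP$ on $\Xi$, with marginal $\PP$, such that $d=\hat\PP(0\in J)>0$.
\end{prop}

\begin{proof}
Go through the switching times in $[0,n)$ in decreasing order. Accept the first one. Accept each further one, $s$, if $s\to t$, where $t$ is the time accepted last.

When $s$ is examined, $t$ is determined by $Z$ and $(w_i)_{i>s}$. By Lemma~\ref{l.link}, \eqref{e.condind} and \eqref{e.switch}, the conditional probability of accepting $s$, given these data, is at least $p_0$. Thus the set $J_n$ of accepted times satisfies $(\omega,J_n)\in\Xi$ and $\EE\#J_n\ge p_0p_1n$.

Average the law of $(\omega,J_n)$ over the shifts by $0,\ldots,n-1$. These averages have marginal $\PP$ and are therefore tight. Any limit is an invariant measure on $\Xi$ which gives mass at least $p_0p_1$ to $\{0\in J\}$. As $\PP$ is ergodic, almost all of its ergodic components have marginal $\PP$. Choose one of these which charges $\{0\in J\}$.
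\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.dynamics}]
For $\hat\PP$-almost every $(\omega,J)$ we can write $J=\{t_i\mid i\in\Z\}$ in increasing order, with $t_{-1}<0\le t_0$ and $i/t_i\to d$. Let $k_i$ be the least integer which satisfies \eqref{e.link} for $t_i\to t_{i+1}$.

We claim that for every $e\in\{0,1\}^\Z$ there is a complete orbit with a lift $\tilde z_t$ such that
\begin{equation}\label{e.itinerary}
\tilde z_{t_i}\in\tilde Q+m_i\pi\ ,\qquad m_0=0\ ,\qquad m_{i+1}=m_i+k_i+e_i\qquad(i\in\Z)\ .
\end{equation}
Indeed, the image of any crossing of $\tilde Q+m_i\pi$ at time $t_i$ contains a crossing of $\tilde Q+m_{i+1}\pi$ at time $t_{i+1}$. By induction, every finite part of \eqref{e.itinerary} is realised, and the claim follows by compactness. These orbits visit $Q\cup(-Q)$ at arbitrarily negative integer times. So they lie in $\cA$, and they avoid $\cU$ if $\beta>\beta_2$. By Propositions~\ref{p.thin} and \ref{p.disk}, they lie in $\partial\cA\setminus\{0\}$.

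(a) Suppose two sequences $e$ agree at the indices $0,\ldots,i-1$ and differ at $i$. Then at time $t_{i+1}$ one orbit lies in $Q$ and the other in $-Q$. Hence $s_n(\omega,x_*/2)\ge2^i$ whenever $t_i\le n$, and the lower growth rate is at least $d\log2$. The interval $I$ constructed next has length $\pi d$.

(b) In \eqref{e.pathwise} the terms containing $g$ are radial, so the angular velocity of $(x,u)$ is at most $C(1+\zeta^2+x^4)$. The angles of $(x,u)$ and $(x,v)$ differ by less than $\pi$. By \eqref{e.moments}, there is thus an integrable function $\Delta(\omega)$ which bounds the change of angle during any subinterval of $[0,1]$, for all non-zero orbits in the attractor. From \eqref{e.itinerary} with $e_i=0$ we get
\[
\pi|k_i|\le\pi+\sum_{t_i\le n<t_{i+1}}\Delta(\theta_n\omega)\ .
\]
By Kac's formula and Birkhoff's theorem, $t_i^{-1}(k_0+\cdots+k_{i-1})$ converges almost surely to a finite constant $\bar k$, and the right side above is $o(t_i)$. Therefore, if the symbol $1$ has frequency $q$ in $(e_i)_{i\ge0}$, then every orbit with \eqref{e.itinerary} has rotation number $\pi(\bar k+qd)$. Let $I=[\pi\bar k,\pi(\bar k+d)]$.

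Given $q\in[0,1]$, extend $(\Xi,\hat\PP)$ by independent labels $\epsilon_n\in\{0,1\}$, $n\in\Z$, of mean $q$, and put $e_i=\epsilon_{t_i}$. Consider the positions at time $0$ of all orbits which satisfy \eqref{e.itinerary}, together with their negatives. They form a non-empty compact subset of $\partial\cA\setminus\{0\}$. This set has a Borel graph and is invariant under the time-one skew product over the extended base. So it carries an invariant measure.

Project this measure to $\Omega\times\R^2$ and average it over the times in $[0,1]$. The result is an invariant measure on $\partial\cA\setminus\{0\}$ for which almost every orbit has rotation number $\pi(\bar k+qd)$. Almost all of its ergodic components have the same properties.
\end{proof}

\section{Indecomposability: Proof of Theorem~\ref{t.structure}}\label{s.indec}

By Section~\ref{s.regimes}, $\Lambda=\partial\cA$ is an invariant continuum which is symmetric under $z\mapsto-z$. By Theorem~\ref{t.dynamics} it is not a point. On the event $F_*$ from \eqref{e.large}, it lies in $D$ and meets both $\{x\le0\}$ and $H$, so it contains crossings of all $Q_i$.

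\begin{lemma}\label{l.twodisks}
Let $K,K'$ be disjoint closed round disks. Almost surely, if the interiors of both meet $\Lambda$, then every subcontinuum of $\Lambda$ which contains $\Lambda\cap K$ meets $K'$.
\end{lemma}

\begin{proof}
Let $F$ be the event that every subcontinuum of $\Lambda$ containing $\Lambda\cap K$ meets $K'$. Its complement is analytic, so it is measurable for the completed $\sigma$-algebra of the past. Let $F_n\in\cG_n$ be the event that each of $K,K'$ meets $\ph_{-n,0}(\overline{B_{\varrho/2}})$ and is not contained in $\ph_{-n,0}(B_{2\varrho})$.

If both interiors meet $\Lambda$, then each disk contains a point of $\cA$ and a point outside $\cA$. By attraction, the latter is not in $\ph_{-n,0}(B_{2\varrho})$ for large $n$. By \eqref{e.small}, $\cA_{-n}\subseteq B_{\varrho/2}$ for infinitely many $n$. So $F_n$ occurs infinitely often.

On $F_n$, suitable segments in $K$ and $K'$ pull back under $\ph_{-n,0}$ to disjoint walls $\gamma$ and $\gamma'$. Choose $j$ for $\gamma$ by Lemma~\ref{l.fold}(iii). Given $\cG_n$, the event
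\[
w_{-n-1}\in\cW_j\qquad\text{and}\qquad\theta_{-n-1}\omega\in F_*
\]
has probability at least $\PP(F_*)\min_j\PP(\cW_j)>0$. Suppose that it occurs. Then $\Lambda_{-n-1}$ contains crossings of $Q_1$ and $Q_3$, and hence points $z\in Q_1$ and $z'\in Q_3$ which $\ph_{-n-1,0}$ maps into $K$.

Let $\cC\subseteq\Lambda$ be a continuum containing $\Lambda\cap K$. Its preimage at time $-n-1$ is a continuum in $D$ which contains $z$ and $z'$, and therefore a crossing of $Q_2$. At time $-n$ the image of this crossing meets $\gamma'$. So $\cC$ meets $K'$, and $F$ occurs. Thus $\PP(F\mid\cG_n)$ is bounded away from zero on $F_n$, and L\'evy's law completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.structure}]
In view of Propositions~\ref{p.trivial}, \ref{p.thin} and \ref{p.disk}, it remains to prove indecomposability and the final statement.

Almost surely, Lemma~\ref{l.twodisks} holds for all pairs of disks with rational centres and radii. Suppose $\Lambda$ is the union of two proper subcontinua. Then one of them, $\cC$, has non-empty interior relative to $\Lambda$. So there are disjoint rational disks $K,K'$, whose interiors meet $\Lambda$, with $\Lambda\cap K\subseteq\cC$ and $K'\cap\cC=\emptyset$. This contradicts the lemma.

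An invariant random compact subset of $\R^2\setminus\{0\}$ returns to a fixed compact annulus at arbitrarily negative times. By attraction, it lies in $\partial\cA$. In cases (a) and (b), $\cA$ has empty interior and connected complement, so it contains no Jordan curve. In case (c), suppose $\cT$ contains a Jordan curve. Then $\R^2\setminus\cA$ lies outside the curve. Since $\cT$ has empty interior, the connected set $\cU$ lies inside it. Hence $\cT=\partial\cU\cap\partial\cA$ equals the curve, which contradicts indecomposability.
\end{proof}

\section{The critical parameters: Proof of Proposition~\ref{p.branches}}\label{s.critical}

We first note that for every $\beta_*\in\R$
\begin{equation}\label{e.usc}
\dist(\cA_\beta,\cA_{\beta_*})\to0\qquad\text{in probability as }\beta\to\beta_*\ .
\end{equation}
Indeed, let $\eps>0$. By \eqref{e.moments} there is $K$ such that $\cA_\beta\subseteq\ph^\beta_{-n,0}(B_K)$ with probability at least $1-\eps$, for all $n$ and all $\beta$ near $\beta_*$. Fix $n$ such that $\ph^{\beta_*}_{-n,0}(B_K)$ is within $\eps$ of $\cA_{\beta_*}$ with probability at least $1-\eps$, and use the continuity of $\ph^\beta_{-n,0}$ in $\beta$.

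All invariant measures are carried by the attractor, by Poincar\'e recurrence. So part (a) follows from \eqref{e.usc} and Proposition~\ref{p.trivial}.

For part (b), we use \eqref{e.usc} and Proposition~\ref{p.thin} at $\beta_2$. Since circles are compact, they imply that for each $\delta>0$
\begin{equation}\label{e.eta}
\eta_\beta(\delta)\ =\ \sup_{|z|=\delta}\PP(z\in\cA_\beta)\ \longrightarrow\ 0\qquad\text{as }\beta\searrow\beta_2\ .
\end{equation}
Fix $\beta>\beta_2$ and $n\in\N$. Let $z_n$ be the first point of the positive $x$-axis which lies in $\cT_n=\partial\cA_n$, so that the segment $[0,z_n]$ is contained in $\cA_n$. For $t\in[0,n]$ put $z_t=\ph_{t,n}^{-1}(z_n)\in\cT_t$.

Further, take the first point of the positive $x$-axis on the curve $\ph_{t,n}(\partial B_\delta)$, and let $\hat z_t\in\partial B_\delta$ be its preimage. The point $\hat z_t$ depends only on the noise in $[t,n]$, so it is independent of $\cA_t$. If $|z_t|>\delta$, then $\ph_{t,n}(\hat z_t)\in[0,z_n]$ and hence $\hat z_t\in\cA_t$. Therefore
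\[
\PP(|z_t|>\delta)\le\eta_\beta(\delta)\qquad\text{for all }t\in[0,n]\text{ and }\delta>0\ .
\]

Average the law of $(\theta_t\omega,z_t)$ over $t\in[0,n]$, and let $n\to\infty$ along a subsequence. The limit is an invariant measure carried by $\cT_\beta$, and it gives mass at most $\eta_\beta(\delta)$ to $\{|z|>\delta\}$ for every $\delta$. Choose an ergodic component $\nu_\beta$, with marginal $\PP$ and carried by $\cT_\beta$, for which the integral of $\min\{|z|,1\}$ is at most the average. Then
\[
\int\min\{|z|,1\}\,d\nu_\beta\le\delta+\eta_\beta(\delta)\qquad\text{for all }\delta>0\ ,
\]
and \eqref{e.eta} yields $\nu_\beta\to\PP\times\delta_0$.

By \eqref{e.moments}, the integrals $\int x^4\,d\nu_\beta$ stay bounded, so $\int x^2\,d\nu_\beta\to0$. The drift has divergence $\beta-x^2$, and the noise field is divergence free. Hence area grows along $\nu_\beta$-almost every orbit at the rate $\beta-\int x^2\,d\nu_\beta$, which tends to $\beta_2>0$. \qed

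\end{document}
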